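\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Lef}{\mathrm{Lef}}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf The local Lefschetz theorem for\\ random complex submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
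Let $M$ be a compact complex manifold of dimension $n$, $L$ a positive line bundle, $E$ a Hermitian holomorphic bundle of rank $r<n$, and $Z$ the zero set of a Gaussian section of $E\otimes L^d$. Set $m=n-r$. We prove that the homotopical Lefschetz theorem holds locally. For $1\le i\le m$, every polyhedron of dimension $i$ in $M$ can be pushed into $Z$ by a homotopy of size $\rho$ which fixes a given subpolyhedron lying in $Z$, except with probability $\exp(-\Theta((d\rho^2)^{m+2-i}))$. The smallest scale at which this holds on the whole of $M$ is of order $(\log d)^{1/(2(m+2-i))}/\sqrt d$. The same estimates hold for the complex Bargmann-Fock field, whose zero set has almost surely the homotopy type of a bouquet of $m$-spheres. We also answer Gayet's two questions on holomorphic percolation, in every dimension and codimension: a crossing fails with probability at most $\exp(-cd^{n+1})$, and this exponent is optimal.
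\end{abstract}

\textsc{Mathematics subject classification 2020}: 32L05, 32Q55, 60G15, 60K35.

\tableofcontents

\section{Introduction}

By the Lefschetz theorem, a smooth ample divisor has the same low-dimensional topology as the ambient manifold. We determine at which scales, and with which probability, this remains true locally for a random divisor or a random submanifold of higher codimension.

\paragraph{Projective manifolds.}
Fix integers $1\le r\le n-1$ and set $m=n-r$. Let $M$ be a compact connected complex manifold of dimension $n$, and $(L,h_L)$ a Hermitian holomorphic line bundle whose Chern form $\omega$ is positive. Distances refer to the K\"ahler metric $\omega$. Let $(E,h_E)$ be a Hermitian holomorphic bundle of rank $r$. The norm $\|s\|^2=\int_M|s|^2\omega^n/n!$ defines a Gaussian measure $\mu_d$ on $H^0(M,E\otimes L^d)$. For large $d$, the zero set $Z_s$ is almost surely a submanifold of complex dimension $m$, and the Lefschetz theorem says that the pair $(M,Z_s)$ is $m$-connected.

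Gayet asked whether this theorem can be seen inside a fixed open set when $s$ is random, and proved the following.

\begin{theorem}[\cite{G}]\label{gayet}
If $U\subset M$ is open with smooth boundary, then $\mathbb E\, b_i(Z_s\cap U)=o(d^n)$ for $i\ne m$, whereas $\mathbb E\, b_m(Z_s\cap U)\sim\binom{n-1}{r-1}d^n\int_U\omega^n$.
\end{theorem}

This result compares orders of growth. It does not relate the topology of $Z_s\cap U$ to that of $U$. For instance, it does not say whether nearby points of $Z_s$ can be joined locally, or whether small loops can be contracted locally. The following definition is the local form of the Lefschetz theorem itself.

\begin{definition}
Let $A,Z\subset M$ and $\rho>0$. We say that $Z$ satisfies $\Lef_i(A,\rho)$ if the following holds. For every finite simplicial complex $K$ of dimension at most $i$, every subcomplex $K_0$, and every continuous $g:K\to A$ with $g(K_0)\subset Z$, there is a homotopy $g_t:K\to M$, constant on $K_0$, such that
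$$g_0=g,\qquad g_1(K)\subset Z,\qquad \dist(g_t(x),g(x))<\rho\quad\text{for all }x,t.$$
\end{definition}

The classical theorem is $\Lef_m(M,\infty)$. Denote by $N(A,\rho)$ the least number of balls of radius $\rho$ covering $A$, and by $A^\rho$ the open $\rho$-neighborhood of $A$. Here is our main theorem.

\begin{theorem}\label{main}
There exist $c,C,R_0,\rho_0>0$ such that for any $1\le i\le m$, any $d$ and $\rho$ with $R_0/\sqrt d\le\rho\le\rho_0$, and any $A\subset M$ containing a ball of radius $\rho$,
$$e^{-C(d\rho^2)^{m+2-i}}\ \le\ \mu_d\{Z_s\text{ does not satisfy }\Lef_i(A,\rho)\}\ \le\ N(A,\rho)\,e^{-c(d\rho^2)^{m+2-i}}.$$
\end{theorem}

Homotopy and homology classes, and the relations between them, are carried by finite complexes. Hence the case $A=M$ gives the following.

\begin{corollary}
Fix $\rho>0$ and $1\le i\le m$. There is $c>0$ such that for large $d$, with probability at least $1-\exp(-cd^{m+2-i})$, the following holds simultaneously for all open sets $U\subset M$ and all base points in $Z_s\cap U$.
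\begin{enumerate}
\item For $j\le i$, the image of $\pi_j(U)$ in $\pi_j(U^\rho)$ is contained in the image of $\pi_j(Z_s\cap U^\rho)$.
\item For $j<i$, a class of $\pi_j(Z_s\cap U)$ which is trivial in $U$ is trivial in $Z_s\cap U^\rho$.
\end{enumerate}
The same holds for integral homology. In particular, if $U$ has smooth boundary and $\rho$ is small in terms of $U$, then for $j<i$,
$$\mathrm{Im}\big(H_j(Z_s\cap U^\rho)\to H_j(Z_s\cap U^{2\rho})\big)\simeq H_j(U).$$
\end{corollary}

We also find the scale below which the Lefschetz theorem breaks down somewhere in $M$. It is different in each degree.

\begin{theorem}\label{scale}
There exist $c,C>0$ such that for $1\le i\le m$, with probability tending to $1$ as $d\to\infty$,
$$c\,\frac{(\log d)^{\frac1{2(m+2-i)}}}{\sqrt d}\ \le\ \inf\{\rho:\ Z_s\text{ satisfies }\Lef_i(M,\rho)\}\ \le\ C\,\frac{(\log d)^{\frac1{2(m+2-i)}}}{\sqrt d}.$$
\end{theorem}

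\begin{example}
Take a Kostlan surface of degree $d$ in $\C P^3$ and a small fixed scale $\rho$. By \cite{SZZ}, the surface misses a given ball of radius $\rho$ with probability $e^{-\Theta(d^4)}$. By Theorem~\ref{main}, local connectedness at this scale, that is $\Lef_1$, fails with probability $e^{-\Theta(d^3)}$. Local simple connectedness, that is $\Lef_2$, fails with probability $e^{-\Theta(d^2)}$.
\end{example}

\begin{remark}
\begin{enumerate}
\item The exponents have a geometric meaning. The property $\Lef_i$ can only fail if $s$ is exponentially close to being singular along a set of complex dimension $\ell=m+1-i$. This imposes about $d^\ell$ conditions, each of probability $e^{-cd}$. The first of these two statements is deterministic, see Theorem~\ref{detlef}.
\item Our proofs exhibit Borel events which contain, or are contained in, the events of the statements. We therefore do not discuss the measurability of the latter.
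\end{enumerate}
\end{remark}

\paragraph{The complex Bargmann-Fock field.}
Let $f:\C^n\to\C^r$ consist of $r$ independent copies of
$$\sum_{\alpha\in\mathbb N^n}\xi_\alpha\sqrt{\pi^{|\alpha|}/\alpha!}\;z^\alpha,$$
where the $\xi_\alpha$ are independent standard complex Gaussians. Let $Z_f$ be its zero set.

\begin{theorem}\label{BF}
The estimates of Theorem~\ref{main} hold for $Z_f\subset\C^n$ with $d=1$, for all $\rho\ge R_0$ and all bounded $A$ containing a ball of radius $\rho$. Almost surely, $Z_f$ is $(m-1)$-connected and has the homotopy type of a bouquet of $m$-spheres.
\end{theorem}

\paragraph{Holomorphic percolation.}
Let $B,B'$ be disjoint closed $3$-balls in the unit sphere of $\C^2$. Gayet \cite{G} asks whether the Bargmann-Fock curve joins $RB$ to $RB'$ inside the ball of radius $R$, with a probability which stays bounded below as $R\to\infty$. He asks the analogous question for curves of large degree in $\C P^2$. We answer both, with the sharp rate.

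Let $\Gamma$ be a nonempty compact connected set. We say that $Z$ \emph{follows $\Gamma$ at scale $\rho$} if a single component of $Z\cap\Gamma^\rho$ meets every ball $B(x,\rho)$ with $x\in\Gamma$.

\begin{theorem}\label{perco}
There exist $c,C,R_0,\rho_0>0$ such that for any such $\Gamma\subset M$ and $R_0/\sqrt d\le\rho\le\rho_0$,
$$e^{-C(d\rho^2)^{n+1}}\le\mu_d\{Z_s\text{ does not follow }\Gamma\text{ at scale }\rho\}\le N(\Gamma,\rho)\,e^{-c(d\rho^2)^{n+1}}.$$
The same holds for $Z_f\subset\C^n$, with $d=1$ and all $\rho\ge R_0$.
\end{theorem}

\begin{corollary}\label{cross}
Let $U$ be a relatively compact connected open set with smooth boundary, in $\C^n$ or in $M$. Let $B,B'$ be disjoint closed subsets of $\partial U$ with nonempty interiors in $\partial U$. There are $c,C>0$ such that for large $R$, respectively large $d$,
\begin{align*}
e^{-CR^{2n+2}}\le\ &\PP\{\text{no path of }Z_f\cap R\bar U\text{ joins }RB\text{ to }RB'\}\le e^{-cR^{2n+2}},\\
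&\mu_d\{\text{no path of }Z_s\cap\bar U\text{ joins }B\text{ to }B'\}\le e^{-cd^{n+1}}.
\end{align*}
The last probability is at least $e^{-Cd^{n+1}}$ if $B$ has diameter less than $\rho_0$.
\end{corollary}

Theorem~\ref{main} alone would only give the exponent $m+1$ in place of $n+1$. Thus it is much more likely that one sheet separates from $Z_s$ than that a crossing is blocked.

\paragraph{Related results.}
The closest work is \cite{G}, where the almost sure connectedness of $Z_f$ is also noted. Cycles of middle dimension in balls of radius $O(1/\sqrt d)$ are constructed in \cite{Gsys}. Ancona and Gayet \cite{AG1,AG2} bound the injectivity radius of $Z_s$, and its Cheeger constant in the case of curves. Their starting point is the distance from $s$ to the discriminant. Since a single almost singular point is far more likely than the events studied here, we have to allow many such points and to measure the dimension of the set that they form.

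When $r=1$ and $\Gamma$ is a point, Theorem~\ref{perco} is an estimate of the hole probability. Such estimates are due to Sodin and Tsirelson \cite{ST} in $\C$, to Zrebiec \cite{Zr} in $\C^n$, and to Shiffman, Zelditch and Zrebiec \cite{SZZ} on projective manifolds. Theorem~\ref{main} can be read as their analogue in positive homotopical degree. Crossing estimates for real nodal lines were proved in \cite{BG,BMW}.

\paragraph{Ideas of the proofs.}
We start from Bott's proof \cite{Bott} of the Lefschetz theorem, which pushes a disc down the gradient of $|s|$. In one variable, the flow lines of this gradient were studied for the Gaussian entire function by Nazarov, Sodin and Volberg \cite{NSV}. We use a much less curved metric on the bundle. A flow line can then travel far only where the section and its Jacobian are both exponentially small, as for Broughton's tame polynomials \cite{Br}. If this almost singular set has dimension less than $\ell$ in a coarse sense, a quantitative Noether normalization provides slices of dimension $n-\ell+1$ which meet it in very small pieces. Where the gradient is small, we force the flow to follow these slices. This confines the flow, at the price of $\ell-1$ units of Morse index.

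For the lower bound, we make $s$ close to a smoothing of an $A_2$ singularity along a subspace of dimension $\ell$. For Theorem~\ref{perco}, we extend a locally constant function from the zero set to a ball, after multiplying it by a polynomial which is small on the almost singular set. We use H\"ormander's Koszul complex method \cite{Ho}, in Andersson's formalism \cite{An}. The extension grows so slowly that it cannot distinguish two large components.

\paragraph{Structure of the article.}
Section~\ref{det} contains the two deterministic theorems. Section~\ref{prob} contains the probabilistic estimates, for a general class of Gaussian fields. In Section~\ref{app} we check that both models belong to this class and prove the results stated above.

\section{Deterministic geometric results}\label{det}

In this section and the next, $B_t\subset\C^n$ is the open ball of radius $t$ about $0$, and $c,C$ denote positive constants depending only on $n$, unless otherwise stated. The parameter $\La$, which will be $\pi d\rho^2/2$, is always assumed to be large in terms of $n$ and of the fixed parameters $\kappa,\theta,\eta,T$.

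\subsection{The almost singular set}

Let $0<\kappa\le1/4$. Throughout this section, $f:B_4\to\C^r$ is a holomorphic map having $0$ as a regular value, $Z=f^{-1}(0)$, and
\begin{equation}\label{bound}
|f(z)|,\ |df(z)|,\ |d^2f(z)|\le e^{\La(|z|^2+\kappa)}\qquad(z\in B_4).
\end{equation}
For a linear map $\alpha:\C^n\to\C^r$, set $\smin(\alpha)=\min_{|v|=1}|\alpha^*v|$. The \emph{almost singular set} of $f$ is
\begin{equation}\label{sigma}
\Sigma=\big\{z\in\bar B_3:\ |f(z)|+\smin(df(z))\le e^{\La(|z|^2-\kappa)}\big\}.
\end{equation}
For $k\ge1$, let $\mathcal P_k$ be the set of polynomials $Q$ on $\C^n$ of degree at most $k$ with $\sup_{B_4}|Q|=1$. The next definition is a coarse version of the inequality $\dim\Sigma<\ell$.

\begin{definition}
Let $1\le\ell\le n$ and $T\ge1$. The set $\Sigma$ is $(\ell,k,T)$-\emph{thin} if there is a set $X\subset\bar B_3$ of fewer than $\binom{k+\ell}{\ell}$ points such that every $Q\in\mathcal P_k$ vanishing on $X$ satisfies $|Q|\le e^{-Tk}$ on $\Sigma$.
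\end{definition}

\begin{lemma}\label{noether}
Assume that $\Sigma$ is $(\ell,k,T)$-thin. There are holomorphic coordinates $w:B_4\to\C^n$, bounded by $C$ and $C$-bi-Lipschitz, and polynomials $p_j(w_1,\dots,w_{\ell-1},w_j)$, $\ell\le j\le n$, with the following properties. Each $p_j$ has degree $k$, is monic of degree $k$ in $w_j$, has coefficients bounded by $e^{Ck}$, and satisfies $|p_j|\le e^{(C-T)k}$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $(e_0,\dots,e_n)$ be a Haar distributed orthonormal basis of $\C^{n+1}$, with coordinate forms $\lambda_0,\dots,\lambda_n$. Choose $\delta=\delta(n)>0$ such that $|\lambda_0(1,0)|\ge8\delta$ with probability at least $3/4$, and set $\hat z=(1,\delta z)$.

On a subspace $V\subset\C^{n+1}$ of dimension $\ell+1$, the homogeneous polynomials of degree $k$ form a space of dimension $\binom{k+\ell}\ell$. We can thus choose, measurably in $V$, such a polynomial $Q_V$ which vanishes at the orthogonal projections of the points $\hat x$, $x\in X$, and has maximum modulus $1$ on the unit sphere of $V$. The mean of $\log|Q_V|$ on this sphere is at least $-Ck$, by the $L^1$ compactness of sup-normalized $\omega_{FS}$-plurisubharmonic functions on $\C P^\ell$.

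For $j\ge\ell$, let $V_j$ be spanned by $e_0,\dots,e_{\ell-1},e_j$. Given $V_j$, the vector $e_j$ is uniform on its unit sphere. By Markov's inequality, some basis satisfies both $|\lambda_0(1,0)|\ge8\delta$ and $|Q_{V_j}(e_j)|\ge e^{-Ck}$ for all $j\ge\ell$. Then $|\lambda_0(\hat z)|\ge4\delta$ on $B_4$, so that the projective transformation $w_j=\lambda_j(\hat z)/\lambda_0(\hat z)$ is bounded and bi-Lipschitz there. Set
$$p_j=Q_{V_j}(e_0+w_1e_1+\dots+w_{\ell-1}e_{\ell-1}+w_je_j)/Q_{V_j}(e_j).$$
The function $\lambda_0(\hat z)^kp_j$ is a polynomial in $z$ of degree at most $k$, which vanishes on $X$ and is bounded by $e^{Ck}$ on $B_4$. Thinness gives the estimate on $\Sigma$.
\end{proof}

\subsection{A deterministic local Lefschetz theorem}

\begin{theorem}\label{detlef}
There is $T_0=T_0(n)$ with the following property. Let $1\le i\le m$, $T\ge T_0$ and $Tk\le\La/2$. If $\Sigma$ is $(m+1-i,k,T)$-thin, then $Z\neq\emptyset$, and for $1\le j\le i$ every continuous map $S^{j-1}\to Z\cap B_1$ extends to a continuous map $D^j\to Z$.
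\end{theorem}

\begin{proof}
Let $\ell=m+1-i$ and take the coordinates of Lemma~\ref{noether}. Write $w=(w',w'')$ with $w'=(w_1,\dots,w_{\ell-1})$, which is void if $\ell=1$. The level sets of $w'$ are called \emph{slices}. They have complex dimension $r+i$. Lengths and gradients $\nabla=(\nabla',\nabla'')$ refer to the flat metric in $w$.

\medskip\noindent\emph{Step 1: the function.}
Choose a smooth strictly plurisubharmonic function $u$ with $0\le u\le1$ and $|\nabla u|\le1$, and set $\Phi=|f|e^{-u}$. We may assume that
\begin{equation}\label{finite}
\text{on each slice, $\Phi$ has finitely many critical points at each positive level.}
\end{equation}
Indeed, add to $u$ a small real polynomial of degree at most $4\ell$ in $(\Re w,\Im w)$. Such polynomials have arbitrary $1$-jets at any $2\ell$ distinct points. The $2\ell$-tuples of distinct points of $B_4\setminus Z$ lying in a common slice form a manifold of dimension $4\ell(r+i)+2\ell-2$. To ask that all of them be critical for $\log\Phi$ on the slice, with the same value, is to impose $4\ell(r+i)+2\ell-1$ independent affine conditions on the polynomial. By Sard's theorem, for almost every polynomial there is no such tuple.

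\medskip\noindent\emph{Step 2: the vector field.}
Let $\Theta=e^{2\La}$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. On $B_4\setminus Z$, define $V=(V',V'')$ by
$$V'=-\chi(|\nabla'\Phi|/\Theta)\,\nabla'\Phi,\qquad V''=-\nabla''\Phi .$$
Then $-d\Phi(V)=|\nabla''\Phi|^2+\chi|\nabla'\Phi|^2\ge|V|^2$. If $|\nabla\Phi|\ge4\Theta$, one of the two partial gradients has norm at least $2\Theta$, so that $|V|\ge\Theta$. Therefore
\begin{equation}\label{dissip}
-d\Phi(V)\ge\Theta|V'|\ \text{ everywhere},\qquad -d\Phi(V)\ge\Theta|V|\ \text{ where }|\nabla\Phi|\ge4\Theta.
\end{equation}
Choose $\ep>0$ such that $\{\Phi\le2\ep\}\cap\bar B_3$ lies in a tubular neighborhood of $Z$ in $B_4$; this neighborhood is empty if $Z$ is. Let $\varphi_t$ be the flow of the smooth field $\zeta(\Phi)V$ on $B_4$, where $\zeta$ is smooth, vanishes on $[0,\ep]$ and is positive on $(\ep,\infty)$.

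\medskip\noindent\emph{Step 3: orbits starting in $B_1$ stay in $B_3$.}
Along such an orbit, $\Phi$ is nonincreasing and at most $e^{5\La/4}$. By (\ref{dissip}), the total variation of $w'$ along the orbit is at most $e^{-3\La/4}$.

Suppose that the orbit reaches $\partial B_3$. It then contains an arc $\gamma\subset\{2\le|z|\le3\}$ joining the two spheres. At a point of $\gamma\setminus\Sigma$ we have $|f|\le e^{1+5\La/4}$ and $|f|+\smin(df)\ge e^{15\La/4}$. Since $|\nabla|f||\ge c\,\smin(df)$, this gives $|\nabla\Phi|\ge4\Theta$. By (\ref{dissip}), the length of $\gamma\setminus\Sigma$ is at most $e^{-3\La/4}$.

Let $w'_0$ be the initial value of $w'$. On $\gamma\cap\Sigma$, for every $j\ge\ell$,
$$|p_j(w'_0,w_j)|\le e^{(C-T)k}+e^{Ck-3\La/4}\le(2e^{C-T})^k.$$
P\'olya's theorem (see \cite{AZ}) states that if $p$ is a monic polynomial of degree $k$ in one variable, then the orthogonal projection of $\{|p|\le t^k\}$ on any real line has measure at most $4t$. Hence the image of $\gamma$ under each real coordinate of $w$ is an interval of length at most $8e^{C-T}+e^{-3\La/4}$. For $T_0$ large, this contradicts the fact that the ends of $\gamma$ are at distance at least $c$.

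\medskip\noindent\emph{Step 4: the orbits which do not approach $Z$.}
Let $\mathcal B$ be the set of $x\in B_1$ such that $\lim_{t\to\infty}\Phi(\varphi_t(x))>\ep$. We claim that $\mathcal B$ lies in a countable union of $C^1$ submanifolds of real codimension at least $i+1$.

The limit set of the orbit of $x\in\mathcal B$ is compact, connected and invariant, and $\Phi$ is constant on it. Thus $V$ vanishes on it. It lies in one slice, because $w'$ has finite variation. By (\ref{finite}), the orbit converges to a zero of $V$.

Let $p$ be a zero of $V$ with $\Phi(p)>\ep$. The nonnegative function $\chi(|\nabla'\Phi|/\Theta)$ vanishes at $p$, hence so does its differential, and $dV'(p)=0$. So the nonzero eigenvalues of $dV(p)$ are those of minus the Hessian of $\Phi$ on the slice. The vectors $v$ tangent to the slice such that $df(v)\in\C f(p)$ form a complex space $W$ of dimension at least $(r+i)-(r-1)=i+1$. The Levi form of $\log|f|$ vanishes on $W$, so that of $\log\Phi$ is negative definite there. A real subspace of $W$ on which the Hessian is nonnegative therefore contains no complex line, and has real dimension at most $\dim_\C W$. It follows that $dV(p)$ has at least $i+1$ positive eigenvalues.

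By the center-stable manifold theorem \cite[Theorem III.7]{Shub}, $p$ has a neighborhood $O_p$ such that the points whose forward orbit stays in $O_p$ lie in a $C^1$ submanifold $W_p$ of codimension at least $i+1$. Countably many $O_p$ cover these zeros. Then $\mathcal B$ is covered by the corresponding sets $\varphi_t^{-1}(W_p)$, $t\in\mathbb N$, which proves the claim.

\medskip\noindent\emph{Step 5: conclusion.}
The orbit of a point of $B_1\setminus\mathcal B$ enters $\{\Phi<2\ep\}\cap B_3$, so $Z\ne\emptyset$. Let $g:S^{j-1}\to Z\cap B_1$ with $j\le i$. Extend it to a map $D^j\to B_1$, and approximate the latter by a smooth map $g'$. By Step 4, after a small generic translation, $g'(D^j)$ avoids $\mathcal B$. If the approximation is close enough, $g$ is homotopic to $g'|_{S^{j-1}}$ in $\{\Phi<\ep\}\cap B_1$, where the flow is stationary. By compactness and the monotonicity of $\Phi$, for large $t$ the disc $\varphi_t\circ g'$ lies in $\{\Phi<2\ep\}\cap B_3$. Thus $g$ is null-homotopic in the tubular neighborhood, and hence in $Z$.
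\end{proof}

\subsection{A deterministic connectedness theorem}

We now make the weakest thinness assumption. Suppose that $\Sigma$ is $(n,k,T)$-thin with $Tk\le\La$. Some $Q\in\mathcal P_k$ vanishes on $X$. By the Bernstein-Walsh inequality, $|Q(x)|\ge16^{-k}$ at some $x\in\bar B_{1/4}$. The sub-mean inequality on $B(x,7/2)$ then gives $\int_{B_3}|\log|Q||\le Ck$. Hence, if $T\ge2C/\kappa$, the function $P=Q^{\lceil\La/(Tk)\rceil}$ satisfies
\begin{equation}\label{P}
|P|\le1\text{ on }B_4,\qquad|P|\le e^{-\La}\text{ on }\Sigma,\qquad\int_{B_3}\big|\log|P|\big|\le\kappa\La.
\end{equation}
In this subsection, $P$ is any holomorphic function satisfying (\ref{P}).

\begin{theorem}\label{detconn}
There are $\delta_1,c_1,\kappa_1\in(0,1/8]$, depending only on $n$, such that if $\kappa\le\kappa_1$, all the points of $Z\cap B_{\delta_1}$ where $|P|>e^{-c_1\La}$ lie in the same component of $Z$.
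\end{theorem}

The proof needs three lemmas. Set $\tau=e^{-3\kappa\La}$.

\begin{lemma}\label{ift}
Let $z\in\bar B_2\setminus\Sigma$ satisfy $|f(z)|\le e^{\La(|z|^2-5\kappa)}$. Then
$$\dist(z,Z)\le4e^{\La(\kappa-|z|^2)}|f(z)|<\tau,$$
and $Z\cap B(z,4\tau)$ lies in one component of $Z$.
\end{lemma}

\begin{proof}
Let $g=e^{-\La|z|^2}f$, with $z$ fixed, and $\alpha=dg(z)$. Then $\smin(\alpha)\ge\frac12e^{-\kappa\La}$, while $|dg-\alpha|\le20e^{-2\kappa\La}$ on $B(z,10\tau)$ by (\ref{bound}). For $a\in\ker\alpha$ with $|a|\le4\tau$, the map $b\mapsto b-\alpha^{-1}g(z+a+b)$ is thus a $\frac12$-contraction of the closed ball of radius $4\tau$ in $(\ker\alpha)^\perp$. In the product of the two balls, $Z$ is the graph of its fixed point $b(a)$, and $|b(0)|\le2|g(z)|/\smin(\alpha)$.
\end{proof}

The second lemma says that a bounded function which is small on $Z$ is small everywhere, up to the factor $P$.

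\begin{lemma}\label{norming}
Let $x\in B_1$ and $10\sqrt\kappa\le\delta\le1/2$. Let $H$ be holomorphic on $B(x,2\delta)$, with $|H|\le1$, and with $|H|\le e^{-\delta^2\La/4}$ on $Z\cap B(x,2\delta)$. Then $|PH|(x)\le e^{-\delta^2\La/10}$.
\end{lemma}

\begin{proof}
Let $\mathcal N=\{|f|\le e^{\La(|z|^2-\delta^2/4)}\}$. By Lemma~\ref{ift}, a point of $\mathcal N\cap\bar B(x,\delta)$ lies in $\Sigma$ or within $4e^{(\kappa-\delta^2/4)\La}$ of $Z$. By (\ref{P}) and Cauchy's estimates,
$$|PH|\le e^{(2\kappa-\delta^2/4)\La}\quad\text{on }\mathcal N\cap\bar B(x,\delta).$$
We may thus assume that $x\notin\mathcal N$. The analytic set $Y=\{z:f(z)\in\C f(x)\}$ has dimension at least $m+1$ at each of its points. On $Y\setminus Z$, the function
$$\Psi=2\log|PH|-\log|f|+\La(|z|^2-|z-x|^2)$$
is the logarithm of the modulus of a holomorphic function. Apply the maximum principle on $(Y\cap B(x,\delta))\setminus\mathcal N$. At boundary points lying in $\mathcal N$ we have $\Psi\le(4\kappa-\delta^2/4)\La$. At those with $|z-x|=\delta$ we have $\Psi\le-3\delta^2\La/4$. Since $\Psi(x)\ge2\log|PH|(x)-\kappa\La$, we obtain $2\log|PH|(x)\le(5\kappa-\delta^2/4)\La\le-\delta^2\La/5$.
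\end{proof}

The third lemma extends locally constant functions, and uses the hypothesis $r<n$.

\begin{lemma}\label{koszul}
Let $\nu=n+1$ and $3\nu\kappa\le\theta\le1/\nu$. Let $Z=Z_0\sqcup Z_1$ be a partition into unions of components. There is an entire function $G$ such that for $b\in\{0,1\}$ and $z\in B_{1/2}$,
\begin{align*}
|G(z)-bP(z)|&\le e^{C\La(\kappa+\theta|z|^2)},\\
|G(z)-bP(z)|&\le e^{C\La(\kappa+\theta|z|^2)-\theta\La/\nu}\qquad\text{if }z\in Z_b\setminus\Sigma.
\end{align*}
\end{lemma}

\begin{proof}
\emph{A smooth extension.} Let $\psi:\C^n\to[0,1]$ be smooth, with $|d\psi|\le C/\tau$, equal to $1$ where $\dist(\cdot,Z_1)\le\tau$ and to $0$ where $\dist(\cdot,Z_1)\ge3\tau$. Lemma~\ref{ift} has two consequences. First, $\psi=b$ on $B(z,\tau)$ for $z\in(Z_b\cap B_1)\setminus\Sigma$. Second,
\begin{equation}\label{supp}
|f|>e^{\La(|z|^2-5\kappa)}\quad\text{on }(\bar B_2\cap\operatorname{supp}d\psi)\setminus\Sigma.
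\end{equation}

\emph{An almost closed cochain.} Let $F=(f_1^\nu,\dots,f_r^\nu)$ and $\tilde F=e^{-\nu\La|z|^2}F$. Consider the exterior algebra generated by $d\bar z_1,\dots,d\bar z_n$ and by symbols $\mathbf e_1,\dots,\mathbf e_r$. Let $\iota$ be the antiderivation with $\iota\mathbf e_a=F_a$ and $\iota\, d\bar z_l=0$. The operator $D=\iota-\db$ satisfies $D^2=0$. For a form $\alpha$, let $\alpha_j$ be its part of degree $j$ in the $\mathbf e_a$, and set
$$\|\alpha\|_t^2=\sum_j\int_{\C^n}|\alpha_j|^2e^{2(j\nu-t)\La|z|^2}.$$
By (\ref{bound}), $\|\iota\alpha\|_t\le e^{C\kappa\La}\|\alpha\|_t$ if $\alpha$ is supported in $\bar B_2$. With $\chi$ as in Step 2 above, let
$$\sigma=\chi\big(e^{6\nu\kappa\La}|\tilde F|\big)\sum_a\frac{\bar F_a\mathbf e_a}{|F|^2},\qquad v=\sum_{j=1}^r\sigma\wedge(\db\sigma)^{j-1}.$$
On $\bar B_2$ we have $|\sigma|+|\db\sigma|\le e^{C\kappa\La-\nu\La|z|^2}$. On the open set $\{|\tilde F|>2e^{-6\nu\kappa\La}\}$ we have $\iota\sigma=1$ and $\iota\db\sigma=0$. There, $(\db\sigma)^r=\iota(\sigma\wedge(\db\sigma)^r)=0$, and so $Dv=1-(\db\sigma)^r=1$.

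Fix a cut-off function $\phi$, equal to $1$ on $B_1$ and supported in $B_2$. Set $\alpha=\phi P(\psi-\db\psi\wedge v)$. Then
$$D\alpha=\phi P\,\db\psi\wedge(Dv-1)-P\,\db\phi\wedge(\psi-\db\psi\wedge v).$$
By (\ref{supp}), the first term vanishes outside $\Sigma$, and on $\Sigma$ we have $|P|\le e^{-\La}$. The second term is supported in $\{|z|\ge1\}$. Hence, for $t=\theta$,
\begin{equation}\label{ind}
\|\alpha\|_t\le e^{C\kappa\La},\qquad\|D\alpha\|_t\le e^{(C\kappa-\theta)\La}.
\end{equation}

\emph{Lowering the degree.} We use the following standard fact. Let $1\le j\le n-1$ and $a\ge1$. For the weight $e^{2a|z|^2}$ on $\C^n$, the Bochner-Kodaira identity gives
$$\|\db\beta\|^2+\|\db^*\beta\|^2\ge c\,a(n-j)\|\beta\|^2$$
on $(0,j)$-forms \cite[Chapters VII and VIII]{De}. By orthogonal projection on $\ker\db$, an $L^2$ form $\gamma$ of type $(0,j)$ with $\db\gamma\in L^2$ can thus be written $\db\beta+\gamma'$, with $\|\beta\|\le C\|\gamma\|$ and $\|\gamma'\|\le C\|\db\gamma\|$.

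Let $1\le j\le r$. Suppose that $\alpha=\alpha_0+\dots+\alpha_j$ is supported in $\bar B_2$, that each $\alpha_l$ is a $(0,l)$-form, and that (\ref{ind}) holds with $t=(r-j+1)\theta$. We have $(D\alpha)_j=-\db\alpha_j$. The fact above, with $a=(j\nu-t)\La$, gives $\alpha_j=\db\beta+\gamma'$ with $\|\beta\|_t\le e^{C\kappa\La}$ and $\|\gamma'\|_t\le e^{(C\kappa-\theta)\La}$. The form
$$\gamma''=\alpha_j-\db(\phi\beta)=(1-\phi)\alpha_j+\phi\gamma'-\db\phi\wedge\beta$$
satisfies $\|\gamma''\|_{t+\theta}\le e^{(C\kappa-\theta)\La}$, because its first and last terms are supported in $\{|z|\ge1\}$. Set
$$\tilde\alpha=\alpha-\alpha_j+\iota(\phi\beta)=\alpha+D(\phi\beta)-\gamma''.$$
Then $D\tilde\alpha=D\alpha-\iota\gamma''+\db\alpha_j$. So $\tilde\alpha$ satisfies our assumptions with $j-1$ in place of $j$, and with a larger $C$.

After $r$ steps we obtain a function $\alpha=\phi P\psi+\iota(\phi\beta)$ which satisfies (\ref{ind}) with $t=(r+1)\theta$. Here $\beta=\sum_a\beta_a\mathbf e_a$ and $\|\beta\|_t\le e^{C\kappa\La}$. H\"ormander's estimate for the weight $e^{-2t\La|z|^2}$ gives an entire function $G$ with $\|G-\alpha\|_t\le e^{(C\kappa-\theta)\La}$.

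\emph{Pointwise estimates.} We have $\|G\|_t\le e^{C\kappa\La}$, and the mean value inequality on balls of radius $1/\La$ gives the first estimate. Let $z\in(Z_b\cap B_{1/2})\setminus\Sigma$ and $\lambda=e^{-\theta\La/\nu}\le\tau$. On $B(z,\lambda)$ we have $G-bP=(G-\alpha)+\iota\beta$ and $|\tilde F|\le e^{C\kappa\La}\lambda^\nu$. The mean value inequality on this ball yields
$$|G(z)-bP(z)|\le\lambda^{-n}e^{C\kappa\La+t\La|z|^2}(e^{-\theta\La}+\lambda^\nu)=2\lambda\,e^{C\kappa\La+t\La|z|^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detconn}]
Let $\theta$ be a small constant depending on $n$. Set $\delta=\delta_1=\sqrt{\theta/\nu}$ and $c_1=(2/3)^{2n}\delta^2/90$. Take a partition $Z=Z_0\sqcup Z_1$ and the function $G$ of Lemma~\ref{koszul}. Let $a=C(\kappa+16\theta\delta^2)$, with the constant $C$ of that lemma. If $\theta$ and then $\kappa$ are small enough, we have $4\delta\le1/2$ and $a\le c_1$.

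The function $H=e^{-2a\La}PG(G-P)$ is bounded by $1$ on $B_{4\delta}$, and by $e^{-\delta^2\La}$ on $Z\cap B_{4\delta}$. By Lemma~\ref{norming}, $|PH|\le e^{-\delta^2\La/10}$ on $B_{2\delta}$. Take logarithms, average, and use (\ref{P}). For small $\kappa$, we find $b\in\{0,1\}$ such that $\log|G-bP|-a\La$ has mean at most $-\delta^2\La/30$ on $B_{2\delta}$. This function is subharmonic, or identically $-\infty$, and is nonpositive on $B_{4\delta}$. For $z\in B_\delta$, the sub-mean inequality on $B(z,3\delta)$ bounds it by $-3c_1\La$. Thus $|G-bP|\le e^{-2c_1\La}$ on $B_\delta$.

At a point of $(Z_{1-b}\cap B_\delta)\setminus\Sigma$ we also have $|G-(1-b)P|\le e^{(a-\delta^2)\La}\le e^{-2c_1\La}$. Hence $|P|\le e^{-c_1\La}$ on the whole of $Z_{1-b}\cap B_\delta$. So no partition can separate two points of $Z\cap B_\delta$ where $|P|>e^{-c_1\La}$.
\end{proof}

\section{The almost singular set of a Gaussian field}\label{prob}

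\subsection{The general setting}

Let $\mathcal F_\La$ be the Fock space of entire maps $G:\C^n\to\C^r$, with the norm $\|G\|^2=(2\La/\pi)^n\int|G|^2e^{-2\La|z|^2}$. Let $\mathcal H$ be a Hilbert space of holomorphic maps $B_5\to\C^r$. Its Gaussian field is $f=\sum\xi_ah_a$, where $(h_a)$ is an orthonormal basis and the $\xi_a$ are independent standard complex Gaussians.

\begin{definition}
The field $f$ is $(\eta,\La)$-\emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item[(A1)] For all $h\in\mathcal H$ and $z\in B_5$, $|h(z)|\le e^{\La(|z|^2+\eta)}\|h\|$.
\item[(A2)] For every $G\in\mathcal F_\La$, there is $h\in\mathcal H$ with $\|h\|\le e^{\eta\La}\|G\|$ and $|h-G|\le e^{-\La/\eta}\|G\|$ on $B_5$.
\end{enumerate}
\end{definition}

By (A2), evaluation at each point maps $\mathcal H$ onto $\C^r$. By Sard's theorem, $0$ is thus almost surely a regular value of $f$. By (A1), the Gaussian seminorm $(\int_{B_5}|f|^2e^{-2\La|z|^2})^{1/2}$ has second moment at most $Ce^{2\eta\La}$. So it is at most $e^{2\eta\La}$, except with probability $2\exp(-ce^{2\eta\La})$. Outside this event, Cauchy's estimates on balls of radius $1/\La$ give
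\begin{equation}\label{sup}
|f|,\ |df|,\ |d^2f|\le e^{\La(|z|^2+3\eta)}\quad\text{on }B_4.
\end{equation}

\subsection{The upper bound}

\begin{proposition}\label{thin}
Let $0<\kappa\le1/4$, $T\ge1$, $0<\eta\le\kappa/(14n+7)$ and $k=\lfloor\eta\La/(7T)\rfloor$. There is $c>0$, depending on $n,\kappa,T,\eta$, with the following property. If $f$ is $(\eta,\La)$-admissible and $1\le\ell\le n$, then with probability at least $1-\exp(-c\La^{\ell+1})$, the bound (\ref{bound}) holds and $\Sigma$ is $(\ell,k,T)$-thin.
\end{proposition}

\begin{proof}
Set $\ep=e^{-\kappa\La}$, $N=\binom{k+\ell}\ell$, and $J_zf=e^{-\La|z|^2}(f(z),df(z))\in\C^{r(n+1)}$. Let $\Delta$ be the set of pairs $(0,\alpha)$ with $\alpha$ not onto. On $\Sigma$ we have $\dist(J_zf,\Delta)\le\ep$. Fix an $\ep e^{-4\eta\La}$-net $\mathcal G$ of $\bar B_3$ with at most $C(e^{4\eta\La}/\ep)^{2n}$ points, and set
$$\mathcal G_f=\{x\in\mathcal G:\ \dist(J_xf,\Delta)\le2\ep\}.$$
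Under (\ref{sup}), the map $z\mapsto J_zf$ is $e^{4\eta\La}$-Lipschitz, so every point of $\Sigma$ is within $\ep$ of $\mathcal G_f$.

Call a sequence $x_1,x_2,\dots$ \emph{free} if for each $j$ there is $Q_j\in\mathcal P_k$ which vanishes at $x_1,\dots,x_{j-1}$ and satisfies $|Q_j(x_j)|\ge e^{-2Tk}$. Suppose that (\ref{sup}) holds and that $\mathcal G_f$ contains no free sequence of length $N$. Let $X$ be a maximal free sequence in $\mathcal G_f$. Any $Q\in\mathcal P_k$ vanishing on $X$ is bounded by $e^{-2Tk}$ on $\mathcal G_f$, hence by $e^{-2Tk}+C\ep\le e^{-Tk}$ on $\Sigma$. So $\Sigma$ is thin.

It remains to bound the probability that a given free sequence $x_1,\dots,x_N$ of $\mathcal G$ lies in $\mathcal G_f$. Let $Y_j=J_{x_j}f+\ep\zeta_j$, where the $\zeta_j$ are standard Gaussian vectors, independent of each other and of $f$. We claim that
\begin{equation}\label{cov}
\mathrm{Cov}(Y_j\mid Y_1,\dots,Y_{j-1})\ge e^{-6\eta\La}\,\mathrm{Id}.
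\end{equation}
Let $v$ be a unit vector and $x=x_j$. There is an affine map $A:\C^n\to\C^r$, with coefficients at most $C\La e^{6Tk}$, such that
$$G(z)=e^{\La(2\langle z,x\rangle-|x|^2)}Q_j(z)^2A(z)$$
satisfies $J_xG=v$. Moreover, $J_{x_l}G=0$ for $l<j$. Since $|Q_j(z)|\le\max(1,|z|/4)^k\le e^{k|z-x|^2}$, we have
$$|G(z)|e^{-\La|z|^2}\le C\La e^{6Tk}(1+|z-x|)e^{-\La|z-x|^2/2},$$
and so $\|G\|\le e^{\eta\La}$. Take $h$ as in (A2), and set $t_l=J_{x_l}(G-h)/\ep$. Then $\|h\|\le e^{2\eta\La}$ and $\sum_l|t_l|^2\le1$. View the $Y_l$ as linear functions of $(f,\zeta)$. At the point $(h,t)$, whose norm is at most $e^{3\eta\La}$, we have $Y_1=\dots=Y_{j-1}=0$ and $Y_j=v$. The conditional covariance is $SS^*$, where $S$ is the restriction of $Y_j$ to the common kernel of $Y_1,\dots,Y_{j-1}$. This proves (\ref{cov}).

A Gaussian vector with identity covariance and arbitrary mean lies within $t$ of $\Delta$ with probability at most $Ct^{2n+2}$. Indeed, the first component contributes $Ct^{2r}$. If $\smin(\alpha)\le t$, then some row of $\alpha$ is within $\sqrt r\,t$ of the span of the others, and this has probability at most $Ct^{2(n-r+1)}$. By (\ref{cov}), it follows that
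$$\PP\{\dist(Y_j,\Delta)\le3\ep\text{ for all }j\}\le\big(C(\ep e^{3\eta\La})^{2n+2}\big)^N.$$
The event that $|\zeta_j|\le1$ for all $j$ is independent of $f$ and has probability at least $C^{-N}$. So the same bound holds, with a larger $C$, for the probability that all the $x_j$ lie in $\mathcal G_f$. Summing over the sequences gives
$$\big(C\ep^2e^{(14n+6)\eta\La}\big)^N\le e^{-\kappa\La N}.$$
Since $N\ge k^\ell/\ell!$, the proposition follows.
\end{proof}

\subsection{The lower bound}

Let $\lambda=e^{-10\La}$. For $1\le\ell\le n$, let $\mathcal S_\ell$ be the set of holomorphic maps $g:B_4\to\C^r$ which are bounded by $e^{17\La}$, and whose partial derivatives of orders $0$ to $3$ are bounded by $\lambda^8$ on $(\{0\}\times\C^\ell)\cap\bar B_3$. This set is convex and symmetric.

\begin{proposition}\label{lower}
Let $f$ be $(\eta,\La)$-admissible, with $\eta\le1/100$.
\begin{enumerate}
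\item If $h\in\mathcal H$ and $\|h\|\le1$, then $\PP(f\in h+\mathcal S_\ell)\ge\exp(-C\La^{\ell+1})$.
\item There is $h$ with $\|h\|\le1$ such that no element of $h+\mathcal S_n$ vanishes in $B_3$.
\item Let $1\le i\le m$ and $\ell=m+1-i$. There is $h$ with $\|h\|\le1$ such that, whenever $f\in h+3\mathcal S_\ell$ has $0$ as a regular value, some map $S^{i-1}\to Z\cap B_{1/2}$ is not null-homotopic in $Z\cap B_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. We use the metric entropy method for small balls, see \cite{KL}. By (\ref{sup}), the set $\mathcal K=\{\sup_{B_4}|g|\le\frac12e^{17\La}\}$ has probability at least $1/2$. For $g\in\mathcal K$, restrict its derivatives of order at most $3$ to $\{0\}\times\C^\ell$. By Cauchy's estimates, these restrictions are determined on $\bar B_3$, up to $\lambda^8/2$, by their Taylor coefficients of degree at most $C\La$, known with precision $e^{-C\La}$. There are at most $C\La^\ell$ such coefficients, each bounded by $e^{C\La}$. So $\mathcal K$ is covered by $\exp(C\La^{\ell+1})$ translates of $\mathcal S_\ell$.

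By Anderson's inequality, no translate of a symmetric convex set is more likely than the set itself. By the Cameron-Martin formula and symmetry, $\PP(f\in h+\mathcal S_\ell)\ge e^{-\|h\|^2}\PP(f\in\mathcal S_\ell)$. See \cite{Bo} for both facts. The first assertion follows.

2. Apply (A2) to the constant map $e^{-\La}(1,0,\dots,0)$.

3. Write $z=(x,y,t)\in\C^{r-1}\times\C^i\times\C^\ell$, and let $q(y)=y_1^3+y_2^2+\dots+y_i^2$. Apply (A2) to $G=e^{-\La}(x,q(y)-\lambda^6)$. We obtain $h$ with $\|h\|\le1$ and $|h-G|\le e^{-100\La}$. Substitute
$$x=\lambda^6X,\qquad y_1=\lambda^2Y_1,\qquad y_j=\lambda^3Y_j\quad(j\ge2),$$
where $(X,Y)$ ranges in a large fixed ball and $|t|\le3$. By Taylor's formula in $(x,y)$, the elements of $3\mathcal S_\ell$ are $O(e^{17\La}\lambda^8)$ there. Hence, for $f\in h+3\mathcal S_\ell$,
\begin{equation}\label{model}
e^\La\lambda^{-6}f=(X,q(Y)-1)+O(e^{-2\La}).
\end{equation}
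By Cauchy's estimates, the same holds for the derivatives in $(X,Y)$.

The Milnor fibre $\{q=1\}$ of the $A_2$ singularity contains two smooth vanishing spheres $S,S'$, of dimension $i-1$, with odd intersection number \cite{AGV}. For $i=1$, these are two distinct pairs of cube roots of unity. Let $\Omega$ be a relatively compact open neighborhood of $S\cup S'$ in $\{q=1\}$. By (\ref{model}) and the implicit function theorem, for each $t$ the zero set near $\{0\}\times\Omega$ is a normal graph, which depends smoothly on $t$. This gives an open embedding
$$\jmath:\Omega\times\{|t|<3\}\to Z$$
which preserves $t$. Since $S'$ is compact, $\jmath(S'\times\{|t|<3\})\cap B_3$ is a properly embedded submanifold of $Z\cap B_3$, of real codimension $i-1$. Its intersection number with the sphere $\jmath(S\times\{0\})\subset B_{1/2}$ is odd. So this sphere is not null-homotopic in $Z\cap B_3$.
\end{proof}

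\section{Applications}\label{app}

\subsection{The Bargmann-Fock field}

Let $x\in\C^n$, $\rho>0$ and $\La=\pi\rho^2/2$. The field
$$z\mapsto f(x+\rho z)\,e^{-\pi\rho\langle z,x\rangle-\pi|x|^2/2}$$
has covariance $e^{2\La\langle z,z'\rangle}\mathrm{Id}$, which is the reproducing kernel of $\mathcal F_\La$. It is therefore $(\eta,\La)$-admissible for every $\eta>0$. We call $z$ the \emph{chart of scale $\rho$} at $x$.

\subsection{The complex projective case}

From now on, constants may depend on $M$, $L$ and $E$. At $x\in M$, choose holomorphic coordinates $y$ which are isometric at $x$, a holomorphic frame of $E$ which is orthonormal at $x$, and a holomorphic frame of $L$ with squared norm $\exp(-\pi|y|^2+O(|y|^3))$. By compactness, this can be done with bounds uniform in $x$. The chart of scale $\rho$ at $x$ is $z=y/\rho$. Set $\La=\pi d\rho^2/2$. We identify a section with $d^{-n/2}$ times its vector of components, seen as a function of $z$. This turns $H^0(M,E\otimes L^d)$ into a Hilbert space $\mathcal H$ as in Section~\ref{prob}.

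\begin{lemma}\label{adm}
For every $\eta\in(0,1)$, there are $\rho_0,\La_0>0$ such that the Gaussian section is $(\eta,\La)$-admissible in every chart of scale $\rho\le\rho_0$ with $\La\ge\La_0$.
\end{lemma}

\begin{proof}
Let $K=2/\eta+80$, and let $\phi$ be the cut-off function used in Lemma~\ref{koszul}, taken with values in $[0,1]$. For $a\ge6$, the function $K\La\phi(z/a)$ has Hessian $O(Kd/a^2)$ in the variable $y$. Fix $a$ so large that, for small $\rho$ and large $d$, the bundle $E\otimes L^d\otimes K_M^{-1}$ still has Nakano curvature at least $cd$ after its metric is multiplied by $e^{K\La\phi(z/a)}$. Note that $d$ is large as soon as $\La$ is.

On $B_{4a}$, the weight of $L^d$ is $\exp(-2\La|z|^2+O(\La\rho a^3))$. For $\rho_0$ small and $\La_0$ large, the integrands defining the squared norms of $\mathcal H$ and $\mathcal F_\La$ therefore agree on $B_{4a}$ up to a factor $e^{\pm\eta\La/2}$. The mean value inequality on balls of radius $1/\La$ gives (A1).

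Let $G\in\mathcal F_\La$, and let $\tilde G=\phi(z/2a)G$, seen as a smooth global section. The form $\db\tilde G$ is supported where $\phi(z/a)=0$. By H\"ormander's estimate \cite[Chapter VIII]{De}, there is a section $u$ with $\db u=\db\tilde G$ and
$$\int_M|u|^2e^{K\La\phi(z/a)}\frac{\omega^n}{n!}\le\frac C{d\rho^2}e^{\eta\La/2}\|G\|^2\le e^{\eta\La/2}\|G\|^2.$$
Then $h=\tilde G-u$ is holomorphic, and $\|h\|\le e^{\eta\La}\|G\|$. On $B_6$, the map $u=G-h$ is holomorphic and the additional weight equals $e^{K\La}$. Hence $|u|\le Ce^{(37-K/2)\La}\|G\|\le e^{-\La/\eta}\|G\|$ on $B_5$, which is (A2).
\end{proof}

\subsection{Proof of the main theorems}

We treat the two models together. The constants are chosen in the following order: $\kappa$ small and $T$ large, both depending only on $n$; then $\eta=\kappa/(14n+7)$; then $\rho_0$ small and $R_0$ large. We take $\rho_0$ below the injectivity radius, and so small that a chart of scale $\rho\le\rho_0$ multiplies the distances of $B_5$ by a factor between $0.99\rho$ and $1.01\rho$.

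\begin{proof}[Proof of Theorem~\ref{main}]
For $0\le j\le i$, set $t_j=40^{j-i-1}\rho$, and choose a $t_j/4$-net of $A$ with at most $CN(A,\rho)$ points. Apply Proposition~\ref{thin} with $\ell=m+1-i$, and then Theorem~\ref{detlef}, in the chart of scale $t_j$ at each point of this net. Outside an event of probability $N(A,\rho)\exp(-c(d\rho^2)^{m+2-i})$, the following holds for every $y\in A$:
\begin{itemize}
\item the zero set $Z$ meets $B(y,5t_0)$;
\item for $1\le j\le i$, every map $S^{j-1}\to Z\cap B(y,t_j/4)$ extends to a map $D^j\to Z\cap B(y,5t_j)$.
\end{itemize}
Let $g:K\to A$ be given, with $g(K_0)\subset Z$. Subdivide $K$ so that the images of the simplices have diameter less than $t_0$. We construct $g_1:K\to Z$, equal to $g$ on $K_0$ and within $6t_j$ of $g$ on the $j$-skeleton. The first property defines $g_1$ on the vertices outside $K_0$. Let $\sigma$ be a $j$-simplex not in $K_0$, and let $y\in g(\sigma)$. By induction, $g_1(\partial\sigma)\subset B(y,7t_{j-1})\subset B(y,t_j/4)$. The second property extends $g_1$ to $\sigma$, within $5t_j+t_0\le6t_j$ of $g$. Since $6t_i<\rho$, the geodesic homotopy from $g$ to $g_1$ establishes $\Lef_i(A,\rho)$.

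For the lower bound, let $B(x,\rho)\subset A$ and use the chart of scale $\rho$ at $x$. By Proposition~\ref{lower}, with probability at least $\exp(-C\La^{m+2-i})$, some $(i-1)$-sphere of $Z\cap B_{1/2}$ is not null-homotopic in $Z\cap B_3$. This sphere bounds a disc in $B_{1/2}\subset A$. The property $\Lef_i(A,\rho)$ would push this disc into $Z\cap B_3$, so it fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BF}]
The previous proof gives the estimates. They imply that almost surely $\Lef_m(B_R,R)$ holds for all large integers $R$. Hence $Z_f$ is nonempty and $(m-1)$-connected. It is a closed complex submanifold of $\C^n$, so it has the homotopy type of a CW complex of dimension at most $m$ \cite{AF}. An $(m-1)$-connected complex of dimension at most $m$ is homotopy equivalent to a bouquet of $m$-spheres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{scale}]
The upper bound follows from Theorem~\ref{main}, since $N(M,\rho)\le Cd^n$. For the lower bound, let $\ell=m+1-i$ and choose $\rho$ such that $\La=\ep(\log d)^{1/(\ell+1)}$. We take $\ep$ so small that the probability in Proposition~\ref{lower}(1) is at least $2d^{-1/4}$. Note that $e^\La=d^{o(1)}$.

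Choose $\lfloor\sqrt d\rfloor$ points $x_a$ at mutual distances at least $d^{-1/4}$. Let $f_a$ be the section read in the chart of scale $\rho$ at $x_a$, and let $h_a$ be given by Proposition~\ref{lower}(3). It suffices to show that, with probability tending to $1$, we have $f_a\in h_a+3\mathcal S_\ell$ for some $a$.

Let $\tilde f_a$ be the Taylor polynomial of $f_a$ of degree $\lceil\log d\rceil$, with an independent Gaussian of variance $d^{-4}$ added to each coefficient. By (A1), outside an event of probability $O(d^{-\infty})$, all the $f_a$ are bounded by $d^{1/100}$ on $B_{9/2}$, and all the added variables by $d^{-2+1/100}$. Cauchy's estimates then give $|f_a-\tilde f_a|\le d^{-1/10}$ on $B_4$, and hence $f_a-\tilde f_a\in\mathcal S_\ell$. In particular, $\PP(\tilde f_a\in h_a+2\mathcal S_\ell)\ge d^{-1/4}$.

The covariance of the section is the Bergman kernel, which is $O(d^ne^{-c\sqrt d\,\dist(x,y)})$ by \cite{MM}. The coefficients of all the $\tilde f_a$ thus form a Gaussian vector of dimension $O(d)$, with covariance at least $d^{-4}\mathrm{Id}$, whose blocks for distinct $a$ have cross-covariances $O(d^{-\infty})$. Its law is therefore within $o(1)$, in total variation, of the product of the laws of the blocks. With probability at least $1-(1-d^{-1/4})^{\lfloor\sqrt d\rfloor}-o(1)$, some $\tilde f_a$ lies in $h_a+2\mathcal S_\ell$, and $f_a\in h_a+3\mathcal S_\ell$.
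\end{proof}

\begin{proof}[Proof of Theorem~\ref{perco}]
The lower bound follows from the first two assertions of Proposition~\ref{lower}, in the chart of scale $\rho$ at a point of $\Gamma$.

For the upper bound, use charts of scale $\rho'=\rho/5$, centered at the points of a $\delta_1\rho'/100$-net of $\Gamma$ with at most $CN(\Gamma,\rho)$ points. In each chart, $B_4\subset\Gamma^\rho$. Call two centers \emph{adjacent} if their distance is at most $\delta_1\rho'/30$; in particular, each center is adjacent to itself. Since $\Gamma$ is connected, so is the adjacency graph. Apply Proposition~\ref{thin} with $\ell=n$. Outside an event of probability $N(\Gamma,\rho)\exp(-c(d\rho^2)^{n+1})$, in the chart at each center $x$ the bound (\ref{bound}) holds, and there is a function $P_x$ satisfying (\ref{P}). By Theorem~\ref{detconn}, the set
$$Z_x=Z\cap B_{\delta_1}\cap\{|P_x|>e^{-c_1\La}\}$$
lies in one component of $Z\cap\Gamma^\rho$.

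We claim that $Z_x\cap Z_{x'}\ne\emptyset$ if $x$ and $x'$ are adjacent. Let $\delta=\min(\sqrt{c_1},\delta_1/20)$. The ball $B_{3\delta}$ of the chart at $x$ lies in the balls $B_{\delta_1}$ of both charts. If the claim fails, then $H=P_xP_{x'}$ is bounded by $e^{-c_1\La}$ on $Z\cap B_{3\delta}$. Lemma~\ref{norming} gives $|P_x^2P_{x'}|\le e^{-\delta^2\La/10}$ on $B_\delta$. But $\int_{B_\delta}|\log|P_x^2P_{x'}||\le C\kappa\La$ by (\ref{P}), which is a contradiction for small $\kappa$.

Hence the sets $Z_x$ are nonempty, and all lie in the same component of $Z\cap\Gamma^\rho$. This component passes within $\rho$ of every point of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cross}]
Let $\Gamma$ be a smooth arc which starts just outside $\bar U$, enters $U$ transversally at an interior point of $B$, runs in $U$, and ends just after leaving it transversally at an interior point of $B'$. For a small fixed $\rho$, the set $\Gamma^\rho\setminus U$ lies in the union of two disjoint closed balls $D$ and $D'$, with $D\cap\partial U\subset B$ and $D'\cap\partial U\subset B'$. If $Z$ follows $\Gamma$ at scale $\rho$, it contains a path in $\Gamma^\rho$ from $D\setminus U$ to $D'\setminus U$. Between its last visit to $D\setminus U$ and its next visit to $D'\setminus U$, this path joins $B$ to $B'$ through $U$.

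The upper bounds now follow from Theorem~\ref{perco}, applied to $(\Gamma,\rho)$ in $M$ and to $(R\Gamma,R\rho)$ in $\C^n$. The lower bounds follow from the first two assertions of Proposition~\ref{lower}, in a chart whose ball $B_3$ contains $B$, respectively $RB$.
\end{proof}

\end{document}
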